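\documentclass[12pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Bo}{B^{\mathrm{out}}}
\newcommand{\Bi}{B^{\mathrm{in}}}
\newcommand{\Split}{\textsc{Split}}

\title{Deterministic Negative-Weight Shortest Paths\\ with Nearly One Logarithm per Scale\\ via Disposable Path Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a \emph{deterministic} algorithm that, for a directed graph with $n$ vertices, $m$ edges and integer weights in $\{-W,\dots,W\}$, finds either all distances from a source or a negative cycle in time
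\[
O(m\log n\cdot\log\log n\cdot\log\log\log n\cdot\log(nW)).
\]
The best previous deterministic bound, due to Duong, is $O((m+n\log\log n)\log^2 n\log(nW))$. Our bound is within a factor $O(\log\log\log n)$ of the best randomized bound, due to Li, Mowry and Rao, and on sparse graphs it is smaller than that bound.

Earlier deterministic near-linear algorithms recurse on overlapping pieces. The overlaps compound, so they must be thin, and thin overlaps make the pieces expensive to combine. We do the combining on \emph{disposable} path covers, which have thick overlaps and are discarded before those can compound.
\end{abstract}

\tableofcontents

\section{Introduction}

An instance of negative-weight single-source shortest paths (SSSP) is a directed graph $G$ with $n$ vertices, $m$ edges, integer edge weights in $\{-W,\dots,W\}$, and a source $s$. An algorithm must return the distances from $s$ or exhibit a cycle of negative weight.

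Bernstein, Nanongkai and Wulff-Nilsen \cite{BNW22} gave the first near-linear time algorithm. Bringmann, Cassis and Fischer \cite{BCF23}, and then Li, Mowry and Rao \cite{LMR25}, removed most of its logarithmic factors. All three algorithms sample low-diameter decompositions and are therefore randomized.

Deterministic near-linear time was reached independently by Haeupler, Jiang and Saranurak \cite{HJS25}, using \emph{path covers}, and by Li \cite{Li25}, using padded decompositions. Duong \cite{Duo26} saved a further logarithm. Each of these algorithms runs $O(\log(nW))$ scaling steps, with the following cost per step.

\begin{center}
\begin{tabular}{lll}
Reference & Time per scaling step & \\ \hline
\cite{BCF23} & $O((m+n\log\log n)\log^2 n)$ & randomized\\
\cite{LMR25} & $O((m+n\log\log n)\log n\log\log n)$ & randomized\\
\cite{HJS25} & $O(m\log^8 n)$ & deterministic\\
\cite{Li25} & $O((m+n\log\log n)\log^3 n)$ & deterministic\\
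\cite{Duo26} & $O((m+n\log\log n)\log^2 n)$ & deterministic\\
This paper & $O(m\log n\log\log n\log\log\log n)$ & deterministic
\end{tabular}
\end{center}

\noindent Before this work, avoiding randomness thus cost a factor $\log n/\log\log n$.

\paragraph{Our result.} We bring this factor down to $\log\log\log n$, and we also remove the additive term $n\log\log n$.

\begin{theorem}[Deterministic SSSP]\label{thm:main}
Negative-weight SSSP can be solved deterministically on a word RAM in time
$O(m\log n\cdot\log\log n\cdot\log\log\log n\cdot\log(nW))$.
\end{theorem}

At every density this improves on \cite{Duo26} by a factor $\Omega(\log n/(\log\log n\log\log\log n))$. For $m=o(n\log\log n/\log\log\log n)$, and in particular for $m=O(n)$, it also improves on the randomized bound of \cite{LMR25}. On dense graphs the randomized bound remains smaller, by a factor $\log\log\log n$.

\paragraph{The Duplication Problem.} A shortest path may cross a fixed cut many times. A randomized algorithm avoids this by hiding the cut from the path. The deterministic algorithms instead let the two sides overlap. If the relevant paths have length $d$ and the overlap has width $d/K$, then a path has to change sides only $O(K)$ times, and $O(K)$ Dijkstra computations combine the solutions for the two sides. In exchange, the overlap is solved twice, and it can be a $1/K$ fraction of the graph.

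\paragraph{Previous Solutions: Thin Overlaps at Every Level.} In \cite{HJS25,Li25,Duo26}, the pieces of each level are cut from the overlapping pieces of the level above. Over $\log n$ levels the total size can grow by a factor $(1+1/K)^{\log n}$, so $K$ is taken to be at least of order $\log n$. This gives $\log^2 n$ Dijkstra computations per scaling step, which is the bound that \cite{Duo26} attains.

\paragraph{Avoiding Compounding via Disposable Covers.} We also build a hierarchy with thin overlaps, but we never solve a node directly from its children. For each node we build new covers with thick overlaps, descend through them for a few levels, and throw them away when the node is solved. Their duplicates never enter the main hierarchy.

Thick covers need not exist in general: in an expander, $K$ must be of order $\log n$. Our main tool is a cover whose quality depends on the number of low-diameter sets that are already known.

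\begin{theorem}[Covers from $k$ Cells; informal version of Theorem~\ref{thm:hierarchy}]
Suppose the vertices are partitioned into $k\ge2$ \emph{cells} of weak diameter at most $\Delta/(C\log\log n)$, for a suitable constant $C$. Then a path cover of size $O(m)$, whose pieces have weak diameter at most $\Delta$ and which covers all paths of length $\Delta/O(\log k\log\log n)$, can be computed deterministically in time $O(m\log k\log\log n)$.
\end{theorem}

The cells of a node are its descendants a few levels further down the thin hierarchy. A node with many cells is expensive, but the hierarchy branches heavily there, and the terms $\log k$ sum to $O(\log n)$ along every root-to-leaf path.

\paragraph{Related works.} We build on several known ideas.
\begin{itemize}
\item Path covers and their layered graphs are from \cite{HJS25}. The three-way split around a pair of large balls appears in \cite{HJS25,Li25}. Our merging lemma is close to the ordered merge of \cite{Duo26}; we implement it with Dial's buckets \cite{Dia69}.
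\item Letting small balls pay more is due to Seymour \cite{Sey95}, and is used in \cite{BFHL25,LMR25,Duo26}. Losses that depend on a number of terminals are familiar from multicut rounding \cite{GVY96,ENSS98}. The additive term in our stopping rule plays the role of the seed volume in \cite{GVY96}.
\item Solving a cluster with a decomposition that was not computed inside it is an idea of Fischer et al.\ \cite{FHLRS25}. Merging size classes in stages appears in \cite{LMR25,Duo26}.
\item The scaling and the extraction of negative cycles follow \cite{Gol95,BNW22,BCF23,LMR25,Li25}.
\end{itemize}
The new ingredients are the cover hierarchy relative to cells (Theorem~\ref{thm:hierarchy}) and the self-reduction that uses it (Lemma~\ref{lem:reduce}). Almost-linear time is known in more general settings, namely minimum-cost flow \cite{vdB23} and real weights \cite{HLLZ26}, with larger overheads.

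\section{Overview}

This section gives intuition only. Write $L\approx\log\log n$.

After scaling, all weights are at least $-1$, and we want a potential that makes them non-negative. Distances are measured with negative weights rounded up to $0$. Inside a set of diameter $d$, a negative walk has length less than $d$, or else it reveals a negative cycle of the input. Suppose the set has an ordered cover by solved pieces, and every walk of length $p$ can be routed through the pieces in order. Then about $d/p$ Dijkstra \emph{sweeps} over the pieces solve the set.

\paragraph{The thin hierarchy.} We build a tree of covers in which the diameter drops by a factor $2^S=\mathrm{polylog}(n)$ per level. The parameter $p$ is smaller than the diameter of the pieces by a factor of about $L\log n$, so the leaves have total size $O(m)$.

Let $Y$ be a node whose children are solved. Sweeping over them until $Y$ is solved would be too slow. However, $O(1)$ sweeps solve any \emph{subset} of $Y$ whose diameter is $2^{2S}$ times smaller than the bound for $Y$, even if it meets many children. So the children provide an oracle, and only $2S=O(\log\log n)$ halvings of the diameter separate that oracle from $Y$.

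\paragraph{Disposable covers.} Suppose $Y$ has $k$ descendants four levels below it. Using them as cells, we build a fresh tree for $Y$ with one level per halving. Its depth is $2S$, and the number of cells can halve only $\log k$ times. Hence $K\approx L(S+\log k)$ already keeps its size linear. The oracle solves its leaves, and $2S\cdot K$ sweeps solve the rest.

\paragraph{Total cost.} Along a root-to-leaf path of the thin hierarchy, the terms $S$ sum to $O(\log n)$. If the hierarchy is regular, so do the terms $\log k$, because it has polynomially many leaves. The total is $O(SL\log n)$ sweeps of the graph. In an irregular hierarchy we rank the cells by size and arrange that a vertex pays only the logarithm of the rank of its own cell.

\paragraph{Applying the idea twice.} Crossing $2S$ halvings with $k$ cells is a smaller copy of the original task, which is to cross $\log n$ halvings with $n$ singleton cells. Applying the same reduction to it replaces the factor $S$ by $O(\log\log\log n)$.

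Finally, the labels and potentials in a sweep lie in a range linear in the size of the cover. After one preprocessing pass, each sweep therefore runs in linear time with buckets.

\section{Preliminaries}

Logarithms are to base $2$. We use a word RAM with words of $\Omega(\log(nW))$ bits. We delete the vertices not reachable from $s$, so that $m\ge n-1$, and we may assume there are no loops or parallel edges. We assume that $n$ exceeds an absolute constant, since Bellman--Ford handles the other cases. Throughout,
\[
L=\lceil\log\log n\rceil,\qquad \Lambda=34L .
\]
We use the deterministic linear-space integer priority queue of Thorup \cite{Tho04}. On $n^{O(1)}$ keys it supports insertion, decrease-key and extract-min in $O(L)$ time each. In particular, it sorts in $O(L)$ time per key.

\paragraph{Graph.} Except in the scaling reduction, we work with one directed graph $H=(V,E,w)$ whose weights are integers and at least $-1$. Walks may repeat vertices and edges, and $|P|$ is the number of edges of a walk $P$. A cycle $C$ is \emph{violating} if $w(C)<|C|$.

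Let $\vol(v)$ be one plus the number of edges of $H$ incident to $v$. A \emph{measure} on $X\subseteq V$ is an integer function $\mu$ with $\vol(v)\le\mu(v)\le n^{O(1)}$. For a set $Y$ we write $\mu(Y)=\sum_{v\in Y}\mu(v)$, and likewise for $\vol$.

\paragraph{Graph distance.} The \emph{length} of an edge is $\ell(e)=\max\{w(e),0\}$. Put
\[
\delta(u,v)=\min\{2n,\ \dist_\ell(u,v)\},
\]
where $\dist_\ell$ is the distance by length in all of $H$. The function $\delta$ is integer-valued and satisfies the triangle inequality. The \emph{diameter} of a set $X$ is $\max_{u,v\in X}\delta(u,v)$. It does not increase when we pass to a subset, and $V$ has diameter at most $2n$. All real parameters below are ratios of $O(\log n)$-bit integers.

\paragraph{Potential adjustment.} A \emph{solution} on $X$ is a function $\phi:X\to\{-n,\dots,0\}$ with $w(u,v)+\phi(u)-\phi(v)\ge0$ for every edge of $H[X]$. It restricts to a solution on every subset. Given a solution, Dijkstra's algorithm applies to $H[X]$ with the adjusted weights \cite{Joh77}.

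To \emph{solve} $X$ means to compute a solution on $X$, or to halt the whole computation on $H$ with a violating cycle. Halting happens at most once, so we account for its cost separately. The next lemma supplies the cycle.

\begin{lemma}\label{lem:long}
Let $X$ have diameter at most $d$, and let $P$ be a walk in $H[X]$ with $w(P)<0$ and $\ell(P)\ge d$. Then a violating cycle can be found in $O(|P|+m\log n)$ time.
\end{lemma}
\begin{proof}
The weight of $P$ is $\ell(P)$ minus its number of negative edges. Hence $|P|>\ell(P)\ge d$.

Suppose $d<2n$. Dijkstra's algorithm finds a path $Q$ in $H$ from the end of $P$ to its start with $\ell(Q)\le d$. The closed walk formed by $P$ and $Q$ has weight less than $d$ and more than $d$ edges. Split it into simple cycles; one of them is violating.

Suppose $d\ge2n$. Split $P$ into a simple path, of weight greater than $-n$, and simple cycles, which have more than $n$ edges in total. If none of these cycles were violating, $w(P)$ would be positive.
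\end{proof}

\section{Path Covers Relative to Cells}

Only the lengths $\ell$ play a role in this section.

\subsection{Definitions and the Main Theorem}

We describe a path cover by listing its clusters in order.

\begin{definition}[Path Cover]
For $p>0$, a \emph{$p$-cover} of $X$ is a sequence $(Y_1,\dots,Y_q)$ of subsets of $X$ with the following property. For every walk $(v_0,\dots,v_z)$ in $H[X]$ of length at most $p$, there are indices $i_0\le\dots\le i_z$ with $v_j\in Y_{i_j}$ for all $j$.
\end{definition}

One-vertex walks show that $\bigcup_iY_i=X$. We always discard empty members. Two operations preserve the definition.
\begin{itemize}
\item \emph{Restriction.} For $Z\subseteq X$, the sequence $(Y_1\cap Z,\dots,Y_q\cap Z)$ is a $p$-cover of $Z$.
\item \emph{Substitution.} Replacing $Y_i$ by a $p$-cover of $Y_i$ gives a $p$-cover of $X$. Indeed, the positions of a walk that receive index $i$ form a walk in $H[Y_i]$ of length at most $p$.
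\end{itemize}

\begin{definition}[Cells]
A family of \emph{cells} in $X$ is a family of disjoint non-empty subsets of $X$. The cells need not cover $X$. For $Y\subseteq X$, let $\kappa(Y)$ be the number of cells that meet $Y$. We call $Y$ \emph{blank} if $\kappa(Y)=0$.
\end{definition}

\begin{theorem}[Cover Hierarchy]\label{thm:hierarchy}
Let $\mu$ be a measure on $X$, and let $\Delta_1\ge\dots\ge\Delta_t>0$ with $1\le t=O(\log n)$. Suppose we are given $k\ge1$ cells in $X$, each of diameter at most $\Delta_t/\Lambda$. Put $h=t+\lceil\log 2k\rceil$. In time $O(Lh\,\mu(X))$ we can deterministically compute an ordered tree of subsets of $X$, with root $X$ at depth $0$, such that:
\begin{enumerate}
\item The leaves are exactly the blank nodes and the nodes at depth $t$.
\item The children of an internal node at depth $i-1$ form a $\frac{\Delta_i}{\Lambda h}$-cover of it.
\item Every non-blank node at depth $i\ge1$ has diameter at most $\Delta_i$.
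\item The leaves have total measure at most $2\mu(X)$, and there are at most $4^h$ of them.
\end{enumerate}
\end{theorem}

A node is the union of the leaves below it. So the nodes at any one depth also have total measure at most $2\mu(X)$.

\subsection{The Algorithm}

The children of a non-blank node $Y$ at depth $i-1<t$ are the members of $\Split(Y)$, run with $\Delta=\Delta_i$ and $p=\Delta/(\Lambda h)$. Note that every cell has diameter at most $\lfloor hp\rfloor$.

\paragraph{Base case.} If $Y$ is blank, $\Split(Y)$ returns $(Y)$.

\paragraph{Balls.} Otherwise let $\kappa=\kappa(Y)$, and pick a vertex $u\in Y$ that lies in a cell. Add to $H[Y]$ a \emph{jump} of length $\lfloor hp\rfloor$ from each vertex to each other vertex of $Y$ in the same cell. In this graph, let $\Bo_i$ be the set of vertices at distance at most $ip$ from $u$, and let $\Bi_i$ be the set of vertices at distance at most $ip$ to $u$.

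Write $B_0\subseteq B_1\subseteq\cdots$ for either sequence, and call $B_{i+1}\setminus B_i$ the $i$-th \emph{ring}. A set \emph{swallows} a cell $A$ if it contains $A\cap Y$ and $A\cap Y\ne\emptyset$. The jumps ensure that
\begin{equation}\label{eq:swallow}
B_{i+h}\text{ swallows every cell that meets }B_i .
\end{equation}
Let $s_i$ be the number of cells swallowed by $B_i$, and let $x_i=\lfloor\log(\kappa/\kappa(B_{i+1}))\rfloor$. An index $0\le i<12hL$ is \emph{good} if
\begin{gather}
\kappa(B_{i+1})\le\kappa/2,\qquad \kappa(B_{i+1})^2\le s_i\kappa,\label{eq:good1}\\
\mu(B_{i+1})\le\Bigl(1+\frac{x_i}{2h}\Bigr)\Bigl(\mu(B_i)+\frac{s_i}{h\kappa}\,\mu(Y\setminus B_i)\Bigr).\label{eq:good2}
\end{gather}

\paragraph{Recursive step.} Grow the two sequences of balls with Dijkstra's algorithm, alternating single machine steps between the two searches. Stop as soon as either search finds a good index. If one search ends without a good index, continue the other.

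\begin{enumerate}
\item \textbf{Case 1: a good index $i$ is found.} If it belongs to the out-balls, return $\Split(Y\setminus\Bo_i)$ followed by $\Split(\Bo_{i+1})$. If it belongs to the in-balls, return $\Split(\Bi_{i+1})$ followed by $\Split(Y\setminus\Bi_i)$.

\item \textbf{Case 2: neither direction has a good index.} The $4h$ rings with indices in $[12hL+h,\,12hL+5h)$ are disjoint. So we can choose $i$ and $j$ in this range such that the $i$-th out-ring and the $j$-th in-ring each have measure at most $\mu(Y)/(4h)$. Put
\[
Y'=Y\setminus\Bo_i,\qquad M=\Bo_{i+1}\cap\Bi_{j+1},\qquad Y''=\Bo_{i+1}\setminus\Bi_j .
\]
Return $\Split(Y')$, then $M$, then $\Split(Y'')$.
\end{enumerate}

\subsection{Correctness}

We first show that in Case 2 both balls reach most of the cells.

\begin{lemma}\label{lem:growth}
If a direction has no good index, then $\kappa(B_{12hL})>\kappa/2$ in that direction.
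\end{lemma}
\begin{proof}
Put $a_j=\kappa(B_{12hj})/\kappa$ for $0\le j\le L$, and suppose $a_L\le1/2$. We will find a good index.

Since $u$ lies in a cell, $a_0\ge1/n$. If $a_{j+1}^2>a_j$ held for all $j<L$, we would get $a_L>n^{-1/2^L}\ge1/2$. So we can fix $j<L$ with $a_{j+1}^2\le a_j$. Let $y=\lfloor\log(1/a_{j+1})\rfloor$. Then $1\le y\le\log k\le h$, and
\[
a_j/2\ \ge\ a_{j+1}^2/2\ >\ 2^{-2y-3}\ \ge\ 2^{-5y}.
\]

Consider the $11h$ indices $i$ with $12hj+h\le i<12h(j+1)$. Each has $s_i\ge a_j\kappa$ by \eqref{eq:swallow}, and $\kappa(B_{i+1})\le a_{j+1}\kappa$. Hence each satisfies \eqref{eq:good1} and has $x_i\ge y$. Suppose they all fail \eqref{eq:good2}. With $\beta_i=\mu(B_i)/\mu(Y)$, this gives
\[
\beta_{i+1}>\Bigl(1+\frac{y}{2h}\Bigr)\Bigl(\beta_i+\frac{a_j}{h}(1-\beta_i)\Bigr).
\]
While $\beta_i\le1/2$, each step adds at least $a_j/(2h)$. So after the first $h$ of these indices, $\beta$ is at least $a_j/2>2^{-5y}$. Each of the remaining $10h$ indices multiplies $\beta$ by at least $1+y/(2h)\ge2^{y/(2h)}$, because $1+z\ge2^z$ for $z\in[0,1]$. The final value of $\beta$ then exceeds $1$, which is impossible.
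\end{proof}

\paragraph{Progress.} In Case 1, \eqref{eq:good1} and $\kappa(B_{i+1})\ge1$ give $s_i\ge1$. Also $s_i\le\kappa(B_{i+1})\le\kappa/2$. Therefore
\begin{equation}\label{eq:progress1}
1\le\kappa(B_{i+1})\le\kappa/2,\qquad 1\le\kappa(Y\setminus B_i)=\kappa-s_i<\kappa .
\end{equation}
In Case 2, Lemma~\ref{lem:growth} and \eqref{eq:swallow} show that $\Bo_i$ and $\Bi_j$ each swallow more than $\kappa/2$ cells. Therefore
\begin{equation}\label{eq:progress2}
\kappa(Y')<\kappa/2,\qquad\kappa(Y'')<\kappa/2 .
\end{equation}
Every recursive call thus lowers $\kappa$, and we may argue by induction on $\kappa$.

\begin{lemma}\label{lem:cover}
$\Split(Y)$ is a $p$-cover of $Y$, and each non-blank member has diameter at most $\Delta$.
\end{lemma}
\begin{proof}
Take a walk in $H[Y]$ of length at most $p$. From its first visit to $\Bo_i$ onward, it stays in $\Bo_{i+1}$. So $(Y\setminus\Bo_i,\Bo_{i+1})$ is a $p$-cover of $Y$. Up to its last visit to $\Bi_j$, it stays in $\Bi_{j+1}$. So $(\Bi_{j+1},Y\setminus\Bi_j)$ is a $p$-cover as well.

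Restricting the second cover to $\Bo_{i+1}$ and substituting it into the first gives $(Y',M,Y'')$. In both cases the covering claim now follows by induction and substitution.

Every non-blank member is the set $M$ of some call. An edge or jump from $a$ to $b$ has length at least $\delta(a,b)$. Hence every $v\in M$ satisfies
\[
\delta(u,v),\ \delta(v,u)\ \le\ (12hL+5h)p\ \le\ 17hLp=\Delta/2 .\qedhere
\]
\end{proof}

This proves items 1--3 of Theorem~\ref{thm:hierarchy}.

\subsection{Size and Time Complexity}

We track two potentials. For non-blank $Y$ put
\[
\Phi(Y)=\mu(Y)\,(2\kappa(Y))^{1/h},\qquad \Gamma(Y)=\kappa(Y)^2 .
\]
For blank $Y$ put $\Phi(Y)=\mu(Y)$ and $\Gamma(Y)=1$.

\begin{lemma}\label{lem:size}
The members $Z$ of $\Split(Y)$ satisfy $\sum_Z\Phi(Z)\le2^{1/h}\Phi(Y)$ and $\sum_Z\Gamma(Z)\le4\Gamma(Y)$.
\end{lemma}
\begin{proof}
The blank case is trivial. Otherwise let $g=(2\kappa)^{1/h}$, so that $\Phi(Y)=g\mu(Y)$.

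\paragraph{Case 1.} By induction, it suffices to show that replacing $Y$ by $B_{i+1}$ and $Y\setminus B_i$ increases neither potential. Both sets are non-blank by \eqref{eq:progress1}. From $2^{x_i/h}\ge1+x_i/(2h)$ and \eqref{eq:good2},
\[
\Phi(B_{i+1})\le g\,2^{-x_i/h}\mu(B_{i+1})\le g\Bigl(\mu(B_i)+\frac{s_i}{h\kappa}\mu(Y\setminus B_i)\Bigr).
\]
By Bernoulli's inequality,
\[
\Phi(Y\setminus B_i)=g\Bigl(1-\frac{s_i}{\kappa}\Bigr)^{1/h}\mu(Y\setminus B_i)\le g\Bigl(1-\frac{s_i}{h\kappa}\Bigr)\mu(Y\setminus B_i).
\]
The two right-hand sides add up to $g\mu(Y)$. For $\Gamma$, condition \eqref{eq:good1} gives
\[
\kappa(B_{i+1})^2+(\kappa-s_i)^2\le s_i\kappa+\kappa(\kappa-s_i)=\kappa^2 .
\]

\paragraph{Case 2.} We claim that the members of $\Split(Y')$ contribute at most $g\mu(Y')$ to the first sum and at most $\kappa^2$ to the second. This is clear if $Y'$ is blank. Otherwise it follows from induction, since \eqref{eq:progress2} gives $2^{1/h}\Phi(Y')\le g\mu(Y')$ and $4\Gamma(Y')\le\kappa^2$. The same holds for $Y''$. Moreover, $\Phi(M)\le g\mu(M)$ and $\Gamma(M)\le\kappa^2$.

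So the second sum is at most $3\kappa^2$. Only the two chosen rings are duplicated, and hence the first sum is at most
\[
g\bigl(\mu(Y')+\mu(M)+\mu(Y'')\bigr)\le g\Bigl(1+\frac1{2h}\Bigr)\mu(Y)\le2^{1/h}\Phi(Y).\qedhere
\]
\end{proof}

Apply Lemma~\ref{lem:size} at each of the $t$ levels. The leaves have total measure at most $2^{t/h}(2k)^{1/h}\mu(X)\le2\mu(X)$, and their number is at most $4^tk^2\le4^h$. This proves item 4. The next lemma completes the proof of Theorem~\ref{thm:hierarchy}.

\begin{lemma}
The tree can be computed in $O(Lh\,\mu(X))$ time.
\end{lemma}
\begin{proof}
\emph{One search.} We keep the current set $Y$, and its intersection with each cell, as doubly linked lists. We also keep the values $\mu(Y)$ and $\kappa(Y)$.

Jumps are not stored. When a search first settles a vertex of a cell, it inserts one token for the cell, with key larger by $\lfloor hp\rfloor$. When the token is extracted, the vertices of the cell in $Y$ are relaxed to its key, and all of them belong to the ball being computed. Counters for the cells give $s_i$ and $\kappa(B_{i+1})$.

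The test for index $i$ depends only on $B_i$ and $B_{i+1}$. So it is evaluated just once for each stretch of empty rings, and the search then moves to the ring of the next key. It follows that testing all indices up to $i$ takes $O(L\mu(B_{i+1}))$ time.

Because the two searches alternate, Case 1 costs $O(L\mu(B_{i+1}))$ in all. This includes copying $B_{i+1}$, deleting $B_i$ from the lists, and undoing the marks of both searches. Case 2 costs $O(L\mu(Y))$.

\emph{Runs.} In Case 1 we execute the call on $Y\setminus B_i$ in place and postpone the call on $B_{i+1}$. A \emph{run} is a maximal sequence of calls executed in place. It starts with a non-blank set $Y$ and ends with Case 2. Runs are executed one at a time, so they can share arrays indexed by $V$.

A run costs $O(L)$ times the sum of $\mu(Y)$ and the measures of the balls it postpones. Each of these two terms is at most the total measure of the tree leaves that descend from the run.

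Now follow the runs from which one leaf descends. Each run after the first either starts a new level of the tree, or starts with at most half as many cells as the preceding run, by \eqref{eq:progress1} and \eqref{eq:progress2}. The number of cells never increases. So there are at most $t+\log k\le h$ such runs, and item 4 gives the bound.
\end{proof}

\section{Deterministic Negative Weight SSSP}

Theorem~\ref{thm:main} follows from the next two lemmas. The first is the standard scaling reduction, and we include a proof in Appendix~\ref{sec:basic}.

\begin{lemma}[Scaling]\label{lem:scaling}
Negative-weight SSSP reduces deterministically, in $O(m\log(nW))$ additional time, to $O(\log(nW))$ tasks of the following form: solve $V$ in a graph $H$ that has the edges of $G$ and integer weights at least $-1$.
\end{lemma}

\begin{lemma}\label{lem:onescale}
In such a graph $H$, the set $V$ can be solved deterministically in time $O(m\log n\log\log n\log\log\log n)$.
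\end{lemma}

We need one more subroutine, also proved in Appendix~\ref{sec:basic}.

\begin{lemma}[Merging]\label{lem:merge}
Let $X$ have diameter at most $d$. Given a $p$-cover $(Y_1,\dots,Y_q)$ of $X$ of polynomial total size and a solution on each $Y_i$, we can solve $X$ in time $O\bigl((L+d/p)\sum_i\vol(Y_i)\bigr)$.
\end{lemma}

\subsection{An Algorithm for the Extension Problem}\label{sec:alg}

The following problem asks us to extend a solver for small diameters across $T$ halvings.

\begin{definition}[Extension Problem]\label{def:ext}
Let $T$ be an integer with $1\le T=O(\log n)$. An \emph{instance of span $T$} consists of:
\begin{itemize}
\item a set $X$, a bound $d>0$ on its diameter, and a measure $\mu$ on $X$;
\item $k\ge1$ cells in $X$, each of diameter at most $d/4^T$;
\item a solution on the set $U$ of vertices of $X$ that lie in no cell;
\item an oracle that solves any $Z\subseteq X$ of diameter at most $d/2^T$ in time $O(R\,\mu(Z))$.
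\end{itemize}
We say that span $T$ \emph{has rate $F$} if, in every such instance, $X$ can be solved in time
\[
O\bigl((F\cdot(T+\log k)+R)\,\mu(X)\bigr),
\]
including the time spent in the oracle.
\end{definition}

One level of covers per halving gives a first bound.

\begin{lemma}\label{lem:direct}
If $2^T\ge\Lambda$, then span $T$ has rate $TL$.
\end{lemma}
\begin{proof}
Put $\Delta_i=d/2^i$ and apply Theorem~\ref{thm:hierarchy} with $t=T$. The cells qualify because $d/4^T\le\Delta_T/\Lambda$, and $h=O(T+\log k)$.

Blank leaves lie in $U$, so they already have solutions. The oracle solves the other leaves in total time $O(R\mu(X))$. Solve the internal nodes bottom-up with Lemma~\ref{lem:merge}. At each of them the ratio of the diameter bound to the cover parameter is $2\Lambda h$. So each of the $T$ depths costs $O(Lh\,\mu(X))$.
\end{proof}

The main step replaces a span by roughly its logarithm and loses only a constant factor.

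\begin{lemma}[Self-Reduction]\label{lem:reduce}
Let $S=\lceil\log(T\Lambda)\rceil$, and assume $5S\le T$. If span $2S$ has rate $F\ge L$, then span $T$ has rate $O(F)$.
\end{lemma}

Fix an instance of span $T$. We describe the algorithm for Lemma~\ref{lem:reduce} here and analyze it in the next two subsections.

\paragraph{Building the thin hierarchy.} Let $i_0=\lceil T/S\rceil$ and $t=i_0+3$, and put $\Delta_i=d/2^{iS}$ for $0\le i\le t$. Build the tree of Theorem~\ref{thm:hierarchy}. Since $t\le T$, we have $h=O(T+\log k)$. Let $\lambda(Y)$ be the number of leaves in the subtree of a node $Y$.

We solve the nodes of depth at most $i_0$ bottom-up. The deeper nodes serve only to define new cells.

\paragraph{Base case.} A blank node inherits its solution from $U$. A non-blank node at depth $i_0$ is given to the oracle.

For the remaining three paragraphs, let $Y$ be a non-blank node at depth $i<i_0$ whose children are solved.

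\paragraph{A measure and an oracle for $Y$.} For $v\in Y$ put
\[
\mu_Y(v)=\vol(v)\cdot\#\{\text{leaves below $Y$ that contain $v$}\}.
\]
The new oracle receives a set $Z\subseteq Y$ of diameter at most $\Delta_{i+2}$. It restricts the children of $Y$ and their solutions to $Z$, and applies Lemma~\ref{lem:merge}.

\paragraph{Cells for $Y$.} List the non-blank descendants of $Y$ at depth $i+4$ as $D_1,D_2,\dots$, in order of non-increasing $\lambda$. Remove from each $D_j$ the vertices of the earlier ones, and drop the sets that become empty. Call the resulting sets $A_1,\dots,A_r$, in the same order. Put $\rank_Y(v)=j$ for $v\in A_j$, and $\rank_Y(v)=r$ if $v\in Y$ lies in no $A_j$.

\paragraph{Solving $Y$.} Let $k_0=0$, and let $k_a=2^{2^aS}$ for $a\ge1$. Put
\[
Y_a=Y\setminus\bigcup_{j\le\min\{k_a,r\}}A_j ,
\]
and let $b$ be the least index with $k_b\ge r$. The set $Y_b$ inherits its solution from $U$.

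For $a=b-1,\dots,0$, solve $Y_a$ as an instance of span $2S$. This instance has diameter bound $\Delta_i$, measure $\mu_Y$, and the new oracle. Its cells are the sets $A_j$ with $k_a<j\le\min\{k_{a+1},r\}$. The vertices in none of these cells form $Y_{a+1}$, which has just been solved. The last instance solves $Y_0=Y$. Only its solution is kept, and all covers built inside these instances are discarded.

\subsection{Correctness}

We must check that every call meets its hypotheses.

\paragraph{The hierarchy and the base case.} We have $tS\le T+4S$, $\Lambda\le2^S$ and $5S\le T$. Hence
\[
\Delta_t/\Lambda\ \ge\ d/2^{T+5S}\ \ge\ d/4^T ,
\]
so the given cells satisfy the hypothesis of Theorem~\ref{thm:hierarchy}. A non-blank node at depth $i_0$ has diameter at most $\Delta_{i_0}\le d/2^T$, so the given oracle accepts it.

\begin{lemma}\label{lem:valid}
Let $Y$ be a non-blank node at depth $i<i_0$. Then $1\le r\le\min\{n,\lambda(Y)\}$, $1\le b\le L$, and $Y_b\subseteq U$. For each $a<b$, the data for $Y_a$ form an instance of span $2S$ whose oracle has parameter $R'=L+h/T$.
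\end{lemma}
\begin{proof}
Note that $i+4\le t$. Each vertex of $Y$ lies in some $D_j$ or in a blank leaf, because every internal node is the union of its children. A vertex of an original cell lies in no blank leaf, so $r\ge1$. A vertex of $Y_b$ lies in no $D_j$, so it lies in a blank leaf and hence in $U$.

The $A_j$ are disjoint and non-empty, and they come from nodes with disjoint subtrees. So $r\le\min\{n,\lambda(Y)\}$. Since $k_L\ge n$, we get $1\le b\le L$.

Now let $a<b$. Then $k_a<r$, so the instance has at least one cell. The set $Y_a\subseteq Y$ has diameter at most $\Delta_i$. Each $A_j$ has diameter at most $\Delta_{i+4}=\Delta_i/4^{2S}$. The new oracle accepts diameters up to $\Delta_{i+2}=\Delta_i/2^{2S}$. Finally, $\vol(v)\le\mu_Y(v)\le2\mu(X)$, so $\mu_Y$ is a measure.

It remains to time the new oracle. The children of $Y$, restricted to $Z$, form a $p$-cover of $Z$ with $p=\Delta_{i+1}/(\Lambda h)$. Thus
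\[
\Delta_{i+2}/p=\Lambda h/2^S\le h/T .
\]
Every child containing $v$ has a leaf in its subtree containing $v$. So the restricted cover has total volume at most $\mu_Y(Z)$. Each vertex of $Y$ stores the children that contain it, with its value in their solutions. Sorting these entries for the vertices of $Z$ produces the restricted cover in $O(L\mu_Y(Z))$ time. Lemma~\ref{lem:merge} then takes $O((L+h/T)\mu_Y(Z))$ time.
\end{proof}

By induction from the bottom, all nodes of depth at most $i_0$ are solved, including the root $X$.

\subsection{Time Complexity}

The main cost is governed by the ranks, and these telescope.

\begin{lemma}\label{lem:rank}
Let $Z$ be a leaf and let $v\in Z$. Then $\sum_Y\log\rank_Y(v)\le8h$, where $Y$ ranges over the proper ancestors of $Z$ of depth less than $i_0$.
\end{lemma}
\begin{proof}
Let $Y^j$ be the ancestor of $Z$ at depth $j$, and put $Y^j=Z$ once $j$ reaches or exceeds the depth of $Z$. We claim that every $Y^i$ in the sum satisfies
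\[
\rank_{Y^i}(v)\le\lambda(Y^i)/\lambda(Y^{i+4}).
\]
If $Y^{i+4}$ is blank, then $\lambda(Y^{i+4})=1$, and the rank is at most $r\le\lambda(Y^i)$. Otherwise $Y^{i+4}$ is a node at depth $i+4$, so it is some $D_j$ in the list for $Y^i$. It contains $v$, so the rank is at most $j$. The list is sorted, so $j\,\lambda(D_j)\le\lambda(Y^i)$. This proves the claim.

The values $\lambda(Y^j)\ge1$ are non-increasing in $j$. The sum therefore telescopes to at most $4\log\lambda(X)$, and $\lambda(X)\le4^h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Building the hierarchy takes $O(Lh\,\mu(X))$ time. The calls to the given oracle take $O(R\mu(X))$ time in total.

For a node $Y$, computing $\mu_Y$, the sets $A_j$ and $Y_a$, and the lists for the new oracle takes $O(L\mu_Y(Y))$ time. The values $\mu_Y(Y)$ at one depth sum to at most $2\mu(X)$. So this bookkeeping costs $O(LT\mu(X))$ overall.

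The instance for $Y_a$ has at most $k_{a+1}$ cells, and $\log k_{a+1}=2^{a+1}S$. By Lemma~\ref{lem:valid} and $F\ge L$, it is solved in time
\[
O\bigl((F\,2^aS+h/T)\,\mu_Y(Y_a)\bigr).
\]
If $v\in Y_a$ and $a<b$, then $k_a<\rank_Y(v)$. This means that $a=0$ or $2^aS<\log\rank_Y(v)$. Summing over the at most $L$ values of $a$, the instances for $Y$ take time
\[
O\Bigl(\sum_{v\in Y}\mu_Y(v)\,\bigl(FS+F\log\rank_Y(v)+Lh/T\bigr)\Bigr).
\]

Expand the definition of $\mu_Y$ and sum over all $Y$. A pair $(v,Z)$, where $Z$ is a leaf containing $v$, contributes with weight $\vol(v)$ at no more than $i_0$ ancestors of $Z$. We have $i_0S\le2T$ and $i_0\le T$. With Lemma~\ref{lem:rank}, the total contribution of the pair is
\[
O\bigl(\vol(v)(FT+Fh+Lh)\bigr)=O\bigl(\vol(v)\,F\,(T+\log k)\bigr).
\]
The weights $\vol(v)$ of all pairs sum to at most $2\mu(X)$, which gives the stated rate.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onescale}]
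Put
\[
T_0=\lceil\log n\rceil+2,\qquad T_1=2\lceil\log(T_0\Lambda)\rceil,\qquad T_2=2\lceil\log(T_1\Lambda)\rceil .
\]
Then $T_1=\Theta(\log\log n)$ and $T_2=\Theta(\log\log\log n)$. Since $2^{T_2}\ge\Lambda$, Lemma~\ref{lem:direct} shows that span $T_2$ has rate $T_2L$. For $n$ above an absolute constant, $5T_2/2\le T_1$ and $5T_1/2\le T_0$. Two applications of Lemma~\ref{lem:reduce} show that span $T_1$, and then span $T_0$, has rate $O(T_2L)$. Instances are nested only three deep, so each nesting level can keep its own arrays indexed by $V$.

Take $X=V$, $d=2n$ and $\mu=\vol$, with the $n$ singletons as cells and $U=\emptyset$. We have $d/2^{T_0}<1$, so the oracle receives only sets $Z$ of diameter $0$. If $H[Z]$ has a negative edge, Lemma~\ref{lem:long} with diameter bound $0$ turns it into a violating cycle. Otherwise the zero function is a solution. Hence $R=1$, and $V$ is solved in time $O(T_2L\,(T_0+\log n)\,m)$.

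If the computation halts, the walk used to extract the cycle has no more edges than the time spent so far (see Appendix~\ref{sec:basic}). The extraction therefore fits within the same bound.
\end{proof}

\begin{remark}
A third application of Lemma~\ref{lem:reduce} gains nothing, because the new span is always at least $\log\Lambda$. The factor $\Lambda$ comes from the $L$ windows in the proof of Lemma~\ref{lem:growth}, each of which must be wider than a cell. We do not know how to remove the remaining factor $\log\log\log n$.
\end{remark}

\begin{thebibliography}{FHLRS25}
\small
\bibitem[BCF23]{BCF23} K.~Bringmann, A.~Cassis, N.~Fischer. Negative-weight single-source shortest paths in near-linear time: Now faster! FOCS 2023. arXiv:2304.05279.
\bibitem[BFHL25]{BFHL25} K.~Bringmann, N.~Fischer, B.~Haeupler, R.~Latypov. Near-optimal directed low-diameter decompositions. ICALP 2025.
\bibitem[BNW22]{BNW22} A.~Bernstein, D.~Nanongkai, C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022. arXiv:2203.03456.
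\bibitem[Dia69]{Dia69} R.~B.~Dial. Algorithm 360: Shortest-path forest with topological ordering. \emph{Commun.\ ACM} 12(11), 1969.
\bibitem[Duo26]{Duo26} K.~Duong. Size-sensitive padded decompositions for faster deterministic negative-weight shortest paths. arXiv:2609.05590, 2026.
\bibitem[ENSS98]{ENSS98} G.~Even, J.~Naor, B.~Schieber, M.~Sudan. Approximating minimum feedback sets and multicuts in directed graphs. \emph{Algorithmica} 20(2), 1998.
\bibitem[FHLRS25]{FHLRS25} N.~Fischer, B.~Haeupler, R.~Latypov, A.~Roeyskoe, A.~Sulser. A simple parallel algorithm with near-linear work for negative-weight single-source shortest paths. SOSA 2025.
\bibitem[Gol95]{Gol95} A.~V.~Goldberg. Scaling algorithms for the shortest paths problem. \emph{SIAM J.\ Comput.} 24(3), 1995.
\bibitem[GVY96]{GVY96} N.~Garg, V.~V.~Vazirani, M.~Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J.\ Comput.} 25(2), 1996.
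\bibitem[HJS25]{HJS25} B.~Haeupler, Y.~Jiang, T.~Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551, 2025.
\bibitem[HLLZ26]{HLLZ26} I.~M.~Hair, G.~Z.~Li, J.~Li, J.~Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.
\bibitem[Joh77]{Joh77} D.~B.~Johnson. Efficient algorithms for shortest paths in sparse networks. \emph{J.\ ACM} 24(1), 1977.
\bibitem[Li25]{Li25} J.~Li. Deterministic padded decompositions and negative-weight shortest paths. arXiv:2511.07859, 2025.
\bibitem[LMR25]{LMR25} J.~Li, C.~Mowry, S.~Rao. Faster negative-weight shortest paths and directed low-diameter decompositions. arXiv:2510.22721, 2025.
\bibitem[Sey95]{Sey95} P.~D.~Seymour. Packing directed circuits fractionally. \emph{Combinatorica} 15(2), 1995.
\bibitem[Tho04]{Tho04} M.~Thorup. Integer priority queues with decrease key in constant time and the single source shortest paths problem. \emph{J.\ Comput.\ Syst.\ Sci.} 69(3), 2004.
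\bibitem[vdB+23]{vdB23} J.~van den Brand et al. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
\end{thebibliography}

\appendix
\section{Basic Subroutines for SSSP}\label{sec:basic}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Put $N=\sum_i|Y_i|\ge|X|$ and $I=\sum_i\vol(Y_i)$.

\emph{Normalization.} For $v\in Y_i$, let $\phi_i(v)$ be the least weight of a walk in $H[Y_i]$ that ends at $v$, where the empty walk is allowed. Using the given solutions, Dijkstra's algorithm computes all these values in $O(LI)$ time. Each $\phi_i$ is a solution on $Y_i$, and $-|Y_i|<\phi_i(v)\le0$.

\emph{The layered graph.} Create a copy $(v,i)$ for every $v\in Y_i$. Join each copy of $v$ to the next copy of $v$ by an edge of weight $0$. For each copy $(u,i)$ and each edge $(u,v)$ of $H[X]$, add an edge of weight $w(u,v)$ from $(u,i)$ to $(v,j)$, where $j\ge i$ is the least index with $v\in Y_j$, if there is one. Scanning the sets from last to first builds this graph in $O(I)$ time.

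Every walk in the layered graph projects to a walk of the same weight in $H[X]$. Since the sets form a $p$-cover, every walk in $H[X]$ of length at most $p$ is such a projection.

Define
\[
\psi(v,i)=\phi_i(v)-\sum_{j<i}|Y_j|\ \in[-N,0].
\]
Edges within one layer are non-negative after adjustment by $\psi$. Along any edge to a later layer, $\psi$ drops by at least $1$, so these edges are non-negative too.

\emph{Sweeps.} We maintain labels $f:X\to\mathbb Z$, initially $0$. Each $f(v)$ is the weight of a walk in $H[X]$ ending at $v$. Whenever a label is improved, here or in the layered graph, we create a record pointing to the record it came from. The walk can then be recovered, and it has no more edges than the time spent so far.

A \emph{sweep} gives each copy $(v,i)$ the key $f(v)-\psi(v,i)$ and runs Dijkstra's algorithm from all copies with the adjusted weights. It then undoes the adjustment and sets $f(v)$ to the best value among the copies of $v$. If $f>-|X|$ beforehand, all initial keys are integers in $[-N,N]$. Keys only decrease, and they never fall below the least initial key. With one bucket per key value \cite{Dia69}, a sweep therefore takes $O(I)$ time.

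\emph{Rounds.} Perform $\lfloor d/p\rfloor+1$ rounds. Each is a sweep followed by one relaxation of every edge of $H[X]$. If some label is at most $-|X|$ after a round, then its walk weighs less than any simple path in $H[X]$. The walk contains a negative cycle, which is violating, and we halt. The total time is $O((L+d/p)I)$.

\emph{Correctness.} Let $P$ be a walk in $H[X]$ with $\ell(P)\le d$. Repeatedly remove its longest prefix of length at most $p$, together with the following edge if there is one. Every removed part except the last has length more than $p$. So there are at most $\lfloor d/p\rfloor+1$ parts, and one round handles each part. Hence, in the end, $f(v)\le w(P)$ for every such walk $P$ ending at $v$.

If $f(v)\le f(u)+w(u,v)$ for every edge of $H[X]$, then $f$ is a solution. Otherwise, append an offending edge $(u,v)$ to the walk recorded for $u$. This gives a walk ending at $v$ of weight less than $f(v)\le0$. By the previous paragraph its length exceeds $d$, so Lemma~\ref{lem:long} yields a violating cycle.
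\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scaling}]
Let $w_G$ denote the input weights. We maintain integer weights $c$, obtained from $6n\,w_G$ by a known potential adjustment, and an integer $B$ with $c(e)>-3B$ for every edge. Initially $c=6n\,w_G$ and $B=2nW+1$.

While $B\ge3$, define $H$ by $w(e)=\lceil c(e)/B\rceil+1\ge-1$, and solve $V$. There are two outcomes.
\begin{itemize}
\item We obtain a violating cycle $C$. Then $c(C)/B+|C|\le w(C)<|C|$. So $6n\,w_G(C)=c(C)<0$, and we output $C$.
\item We obtain a solution $\phi$. Since $w(e)<c(e)/B+2$, every edge satisfies $c(u,v)+B\phi(u)-B\phi(v)>-2B$. We adjust $c$ by $B\phi$ and replace $B$ by $\lceil2B/3\rceil$.
\end{itemize}
Each iteration multiplies $B-2$ by at most $2/3$. So there are $O(\log(nW))$ iterations, and all numbers have $O(\log(nW))$ bits.

At the end, $c(e)>-6$ for every edge. Every simple cycle then has $6n\,w_G(C)>-6n$, so $G$ has no negative cycle. Run Dijkstra's algorithm from $s$ with the positive weights $c(e)+6$, and undo the potential. For each $v$ this gives the minimum of $6n\,w_G(P)+6|P|$ over all simple paths $P$ from $s$ to $v$. Since $0\le6|P|<6n$, dividing by $6n$ and rounding down gives $\dist_G(s,v)$.
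\end{proof}

\end{document}
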